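\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}

\theoremstyle{definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{question}[equation]{Question}
\newtheorem{remark}[equation]{Remark}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

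\title[Liftings with trivial and infinite fundamental groups]{Examples of liftings with trivial and with infinite fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every prime \(p\) and every \(n\geq 2\), we give a smooth projective \(n\)-fold in characteristic \(p\) with two liftings, one simply connected, the other with infinite fundamental group and Stein universal cover. We also show that the finite groups which can be Galois groups of \'etale covers of one lifting, while another lifting is simply connected, are exactly those generated by their Sylow \(p\)-subgroups.
\end{abstract}

\maketitle

\section{Introduction}

If one lifting of a smooth projective variety to characteristic zero is simply connected, must every other lifting at least have finite fundamental group? We show that this fails in every characteristic, already for surfaces.

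Let \(k=\overline{\mathbb{F}}_p\), let \(q\geq 3\) be a power of \(p\), and let \(R=W(k)[\zeta]\) with \(\zeta\) a primitive \(q\)-th root of unity. Fix an embedding \(R\subset\CC\). A \emph{lifting} of a \(k\)-variety is a smooth projective \(R\)-scheme \(\cX\) with that special fibre, and \(X\) denotes its complex fibre. For \(g,r\geq0\) put
\[
\Gamma_{g,r}=\Big\langle \alpha_1,\beta_1,\dots,\alpha_g,\beta_g,\gamma_1,\dots,\gamma_r\ \Big|\ \gamma_1^q,\dots,\gamma_r^q,\ \prod_i[\alpha_i,\beta_i]\cdot\gamma_1\cdots\gamma_r\Big\rangle .
\]

\begin{theorem}\label{main}
Let \(n\geq2\).
\begin{enumerate}
\item For all \(g,r\geq 0\), there is a smooth projective \(n\)-fold over \(k\) with \(r+1\) liftings whose complex fibres have fundamental groups \(\Gamma_{g,0},\Gamma_{g,1},\dots,\Gamma_{g,r}\).
\item There is a smooth projective \(n\)-fold over \(k\) with liftings \(\cX\) and \(\cY\) such that \(X\) is simply connected, while the universal cover of \(Y\) is finite over the \(n\)-dimensional polydisc, and hence Stein.
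\end{enumerate}
\end{theorem}

By Grothendieck's specialization theorem \cite[X, Corollaire 3.9]{SGA1}, the fundamental groups of any two liftings have the same finite quotients of order prime to \(p\). The theorem gives a converse, of the same shape as Abhyankar's conjecture on covers of affine curves. For a finite group \(G\), write \(p(G)\) for the subgroup generated by its Sylow \(p\)-subgroups.

\begin{corollary}\label{quotients}
For a finite group \(G\) and \(g\geq0\), the following are equivalent.
\begin{enumerate}
\item For some \(q\), there is a smooth projective surface over \(k\) with liftings \(\cX\) and \(\cY\) such that \(\pi_1(X)\cong\Gamma_{g,0}\) and \(G\) is a quotient of \(\pi_1(Y)\).
\item \(G/p(G)\) is a quotient of the surface group \(\Gamma_{g,0}\).
\end{enumerate}
\end{corollary}

Some dependence on the lifting was known. Raynaud found smooth proper schemes whose \(\mathrm{Pic}^\tau\) is not flat \cite[\S4]{Raynaud}, and a finite group scheme may lift to non-isomorphic groups, necessarily of the same order (cf.~\cite[\S2.2]{BMS}). We know of no earlier pair of liftings with one fundamental group finite and the other infinite.

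Section~\ref{singular} gives examples among surfaces with rational double points, and Section~\ref{smooth} turns them into smooth ones. The corollary is proved in Subsection~\ref{finite}.

\section{Singular examples}\label{singular}

Throughout, calligraphic letters stand for objects over \(R\), the matching roman letters for their complex fibres, and a subscript \(0\) for their special fibres. Let \(\varpi=\zeta-1\), a uniformizer of \(R\).

The polynomial
\[
Q(x,y)=\prod_{j=1}^{q-1}\Big(y-\frac{\zeta^j-1}{\varpi}\,x\Big)\in R[x,y]
\]
satisfies \((x+\varpi y)^q=x^q+\varpi^q yQ(x,y)\). This is the identity behind the deformation of Artin--Schreier covers to Kummer covers \cite{SOS}. Put \(s=Q(x,y)-z^{q-1}\). For \(e\in\{0,\varpi\}\), consider the pencil of plane curves of degree \(q\), with parameter \(t\), given by
\begin{equation}\label{pencil}
F_e=x^q-(tz-e^qy)\,s=(x+ey)^q-z\,(ts+e^qyz^{q-2}).
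\end{equation}
The two pencils have the same reduction \(x^q-tzs\). We single out \(q\) points of \(\PP^2\times\mathbb{A}^1\) with values in \(R\):
\[
\xi_\omega=\big([0:\omega:1],\,e^q\omega\big)\quad(\omega^{q-1}=1),\qquad \xi'=\big([-e:1:0],\,0\big).
\]
Since \(s(0,y,z)=y^{q-1}-z^{q-1}\), they reduce to the \(q\) distinct solutions of \(x=t=zs=0\). Their \(t\)-coordinates are the roots of
\[
\rho_e(t)=t^q-e^{q(q-1)}t .
\]
Thus they lie in a single fibre if \(e=0\), and in \(q\) different complex fibres if \(e=\varpi\).

Call an \(R\)-point of an \(R\)-scheme an \emph{\(A_{l-1}\)-section} if the completed local ring at its closed point is \(R\)-isomorphic to \(R[[u,v,w]]/(uv-w^l)\), with the point given by \(u=v=w=0\).

\begin{proposition}\label{local}
Let \(\Phi\in R[[t]][x,y,z]\) be a form of degree \(q\) congruent to \(F_e\) modulo \(\rho_e^{\,q+1}\).
\begin{enumerate}
\item The points \(\xi_\omega\) and \(\xi'\) are \(A_{q-1}\)-sections of \(\{\Phi=0\}\). Their reductions are the only singular points of the special fibre over \(t=0\).
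\item Let \(\tau\) be a root of \(\rho_e\). The complex plane curve \(\Phi|_{t=\tau}=0\) is a line of multiplicity \(q\) if \(e=0\), and has a component of multiplicity one if \(e=\varpi\).
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Modulo \((\varpi,t^2)\) we have \(\Phi=x^q-tzs\), so the singular points in question are given by \(x=zs=0\). Put
\[
\begin{array}{lllll}
z=1,& u=s,& v=t-e^qy,& w=x &\text{near }\xi_\omega,\\[1mm]
y=1,& u=z,& v=ts+e^qz^{q-2},& w=x+e&\text{near }\xi'.
\end{array}
\]
In both cases \(u,v,w\) vanish on the point; for \(\xi'\) this uses \(q\geq3\). As \(\partial s/\partial y\) is a unit at \(\xi_\omega\) and \(s\) is a unit at \(\xi'\), the completed local ring of the ambient space is \(R[[u,v,w]]\). By \eqref{pencil} we have \(F_e=w^q-uv\), and \(\rho_e\) lies in the ideal \(I=(u,v,w)\) of the point. Hence
\[
\Phi=\eta w^q-uv+\theta,\qquad \eta\text{ a unit},\quad \theta\in I^\nu,
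\]
with \(\nu=q+1\). Given such an expression with any \(\nu>q\), write \(\theta=ua+vb+w^\nu c\) with \(a,b\in I^{\nu-1}\). Then
\[
\Phi=(\eta+w^{\nu-q}c)\,w^q-(u-b)(v-a)+ab
\]
is an expression of the same kind in the coordinates \(u-b,\ v-a,\ w\), with \(\nu\) replaced by \(2\nu-2>\nu\). These substitutions converge \(I\)-adically, and in the limit \(\Phi=\eta w^q-uv\). It remains to rescale \(u\) by \(\eta\).

(2) We have \(\Phi|_{t=\tau}=F_e|_{t=\tau}\). If \(e=0\), then \(\tau=0\) and this is \(x^q\). If \(e=\varpi\), choose \(\omega\) with \(\varpi^q\omega\neq\tau\), which is possible as \(q-1\geq2\). The curve passes through \([0:\omega:1]\), and there the differential of its equation is \(-(\tau-\varpi^q\omega)\,ds\neq0\).
\end{proof}

We now insert \(r\) copies of these local models into one family of plane curves. Let \(\cB\) be a smooth projective curve of genus \(g\) over \(R\). Choose distinct points \(a_1,\dots,a_r,a'\) of \(\cB(k)\), and identify the completed local rings of \(\cB\) at these points with \(R[[t_1]],\dots,R[[t_r]],R[[t']]\). For
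\[
\eps=(e_1,\dots,e_r)\in\{0,\varpi\}^r,
\]
let \(\Delta^\eps\subset\cB\) be the relative effective divisor given by \(\rho_{e_i}(t_i)^{q+1}\) at each \(a_i\) and by \((t')^2\) at \(a'\). Its special fibre \(\Delta_0\) does not depend on \(\eps\). Fix a line bundle \(\cL\) on \(\cB\) of degree at least \(\deg\Delta_0+2g+1\), together with trivializations over the completed local rings above. We say that a section \(\Phi\) of \(\cO(q)\boxtimes\cL\) on \(\PP^2\times\cB\) has \emph{type} \(\eps\) if
\begin{equation}\label{type}
\begin{aligned}
\Phi&\equiv F_{e_i}(x,y,z,t_i) &&\bmod\ \rho_{e_i}(t_i)^{q+1}\qquad(1\leq i\leq r),\\
\Phi&\equiv x^q-y^{q-1}z+t'z^q &&\bmod\ (t')^2 .
\end{aligned}
\end{equation}
Such sections exist, because \(H^1(\cB,\cL(-\Delta^\eps))=0\).

Modulo \(\varpi\) the conditions \eqref{type} are independent of \(\eps\). Their solutions over \(k\) form an affine space under the global sections of the very ample line bundle \(\cO(q)\boxtimes\cL_0(-\Delta_0)\). At a point of the threefold \(\PP^2\times(\cB_0\setminus\Delta_0)\), being singular imposes four independent affine conditions. So a general solution \(\Phi_0\) defines a surface \(\cV_0\) which is smooth over \(\cB_0\setminus\Delta_0\) as a \(k\)-variety. It has no singular point above \(a'\) either: the curve \(x^q=y^{q-1}z\) is singular only at \([0:0:1]\), where \(\partial\Phi_0/\partial t'\neq0\). Fix such a \(\Phi_0\).

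For every \(\eps\), there is a section of type \(\eps\) reducing to \(\Phi_0\). Indeed, the reduction of any section of type \(\eps\) differs from \(\Phi_0\) by a section of \(\cO(q)\boxtimes\cL_0(-\Delta_0)\), and the same vanishing of \(H^1\) lifts the latter to \(\cO(q)\boxtimes\cL(-\Delta^\eps)\).

\begin{construction}
For each \(\eps\), choose \(\Phi^\eps\) of type \(\eps\) reducing to \(\Phi_0\), and let \(\cV^\eps\subset\PP^2\times\cB\) be its zero scheme.
\end{construction}

All the \(\cV^\eps\) are flat over \(R\) with special fibre \(\cV_0\). This surface is an ample divisor with finitely many singular points, hence connected and normal. In particular it is irreducible, and all its fibres over \(\cB_0\) are curves. A point at which \(\cV^\eps\) is not smooth over \(R\) specializes to a singular point of \(\cV_0\). By Proposition~\ref{local}~(1), the non-smooth locus therefore consists of \(rq\) disjoint \(A_{q-1}\)-sections.

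Let \(f\colon V^\eps\to B\) be the projection of the complex fibre, and let \(U\subset B\) be a dense Zariski open set over which \(f\) is smooth. For \(b\in B\setminus U\), let \(\gamma_b\in\pi_1(U)\) be a loop around \(b\). Put \(d_b=q\) if \(b\) is the point \(t_i=0\) for an index \(i\) with \(e_i=0\), and put \(d_b=1\) otherwise.

\begin{proposition}\label{regular locus}
The smooth locus \(V^\eps_{\mathrm{sm}}\) has fundamental group \(\Gamma_{g,j}\), where \(j\) is the number of indices with \(e_i=0\). More precisely, the map \(\pi_1(f^{-1}U)\to\pi_1(U)\) induces an isomorphism
\[
\pi_1(V^\eps_{\mathrm{sm}})\cong\pi_1(U)/\langle\!\langle\gamma_b^{d_b}\rangle\!\rangle\cong\Gamma_{g,j}.
\]
\end{proposition}

\begin{proof}
We first check that \(d_b\) is the greatest common divisor of the multiplicities of the components of \(f^{-1}(b)\). Suppose that they are all divisible by some \(d>1\). In a local coordinate \(t\) at \(b\) we can then write \(\Phi^\eps=G^d+tG'+O(t^2)\), for forms \(G,G'\) in \(x,y,z\). These forms have a common zero in \(\PP^2\), which is a singular point of \(V^\eps\). Hence \(b\) is given by \(t_i=\tau\) for some \(i\) and some root \(\tau\) of \(\rho_{e_i}\). For such fibres the assertion is Proposition~\ref{local}~(2).

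The rest is a standard argument (cf.~\cite[Lemma 1.5]{Nori}). A smooth fibre \(C\) is connected, so there is an exact sequence
\[
\pi_1(C)\to\pi_1(f^{-1}U)\to\pi_1(U)\to1 .
\]
The group \(\pi_1(V^\eps_{\mathrm{sm}})\) is the quotient of \(\pi_1(f^{-1}U)\) by the meridians of the components of the removed fibres. The meridian of a component of multiplicity \(d\) over \(b\) maps to a conjugate of \(\gamma_b^d\). Thus \(\pi_1(V^\eps_{\mathrm{sm}})\) modulo the image of \(\pi_1(C)\) is \(\pi_1(U)/\langle\!\langle\gamma_b^{d_b}\rangle\!\rangle\).

Finally, the fibre \(x^q=y^{q-1}z\) over \(t'=0\) lies in \(V^\eps_{\mathrm{sm}}\). It is homeomorphic to a sphere, via \([\lambda:\mu]\mapsto[\lambda\mu^{q-1}:\mu^q:\lambda^q]\), so it has a simply connected neighbourhood in \(V^\eps_{\mathrm{sm}}\). By properness this neighbourhood contains all nearby fibres. Hence the image of \(\pi_1(C)\) is trivial.
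\end{proof}

\begin{remark}
General members of either pencil \eqref{pencil} meet at \(q\) points, with contact of order \(q\) at each. These points are collinear exactly when \(e=0\). Conditions of this kind are a familiar source of Zariski pairs over \(\CC\); see \cite{Artal,ABST}. What matters here is that both configurations have the same reduction.
\end{remark}

\section{Smooth examples}\label{smooth}

Resolving the double points would add components of small multiplicity to the multiple fibres, and so destroy the difference just found. We therefore also extract \(q\)-th roots of the exceptional curves, by a version of the Godeaux--Serre construction \cite{Serre}.

We start with the resolution. The graded ring of the ideal of an \(A_{l-1}\)-section is \(R[u,v,w]/(uv)\) for \(l\geq3\), and \(R[u,v,w]/(uv-w^2)\) for \(l=2\). It is flat over \(R\), so blowing up the section commutes with passing to either fibre. The only possible singularity of the blow-up is \(u'v'=w^{l-2}\), in the chart \(u=u'w\), \(v=v'w\). Repeating this gives a smooth projective \(R\)-scheme \(\cS^\eps\to\cV^\eps\), whose fibres are the minimal resolutions. Formally along each section this is the toric resolution of \(uv=w^q\), so the exceptional locus is a relative simple normal crossings divisor, with a chain of \(q-1\) curves over each section. The special fibre \(\cS_0\) and its exceptional curves do not depend on \(\eps\), and each of these curves is the reduction of exactly one exceptional component of \(\cS^\eps\).

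Fix \(m\geq1\) and \(N>n\geq 2\). We drop \(\eps\) from the notation for the moment. Let \(\cT=\cS^m\), the product being over \(R\). Let \(\cD_2,\dots,\cD_h\) be the pullbacks of the exceptional components from all the factors, let \(\cD_1\) be the empty divisor, and let \(\cD=\sum\cD_i\). Take variables \(Z_{ij}\) for \(1\leq i\leq h\) and \(1\leq j\leq N\). For a monomial \(Z^\alpha\) write \(|\alpha_i|=\sum_j\alpha_{ij}\). Define
\[
\cA=\bigoplus_\alpha\cO_\cT\Big(\sum_i\big\lfloor|\alpha_i|/q\big\rfloor\cD_i\Big)Z^\alpha,\qquad \cP=\operatorname{Proj}_\cT\cA,
\]
where \(\cA\) is graded by total degree. This is the coarse space of a projective bundle on a root stack (compare \cite{KV}), but we only use the displayed formula.

Let \(\ell_i\) be a local equation of \(\cD_i\), with \(\ell_1=1\). Locally, \(\cA\) is a finite free module over the polynomial ring in the elements \(Z_{ij}^q/\ell_i\), with a basis indexed by the \(\alpha\) having all \(\alpha_{ij}<q\). So \(\cP\) is finite over a \(\PP^{hN-1}\)-bundle on \(\cT\) having these elements as homogeneous coordinates. Let \(\cP^\circ\subset\cP\) be the open set on which, for each \(i\), at least one \(Z_{ij}^q/\ell_i\) is nonzero.

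It follows that \(\cP\) is flat and projective over \(R\), with integral fibres of dimension \(2m+hN-1\), and that the complement of \(\cP^\circ\) has codimension at least \(N\) in each fibre. The construction commutes with base change, so \(\cP_0\) and \(\cP_0^\circ\) do not depend on \(\eps\).

\begin{proposition}\label{ambient}
The scheme \(\cP^\circ\) is smooth over \(R\). The projection over \(T\setminus D=(V_{\mathrm{sm}})^m\) induces an isomorphism \(\pi_1(P^\circ)\cong\pi_1(V_{\mathrm{sm}})^m\).
\end{proposition}

\begin{proof}
Work over an affine open set \(\operatorname{Spec}\Lambda\subset\cT\) on which the \(\ell_i\) are defined. By symmetry it suffices to consider the chart on which all the \(Z_{i1}^q/\ell_i\) are nonzero. For \(2\leq i\leq h\), put \(v_i=Z_{i1}/Z_{11}\) and \(\eta_i=v_i^q/\ell_i\). The ring of the chart has a \(\Lambda\)-basis consisting of the products of a monomial in the ratios \(Z_{ij}/Z_{i1}\), \(j\geq2\), with \(\prod_i v_i^{a_i}\eta_i^{b_i}\), where \(0\leq a_i<q\) and \(b_i\in\ZZ\). Hence it is a polynomial ring over
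\[
\Lambda[v_2,\dots,v_h,\eta_2^{\pm1},\dots,\eta_h^{\pm1}]\big/(v_i^q-\eta_i\ell_i)_{2\leq i\leq h}.
\]
We apply the Jacobian criterion at a point of the chart. If \(\ell_i\neq0\) there, the differential of the \(i\)-th equation involves \(d\eta_i\), which occurs in no other. If \(\ell_i=0\), then \(v_i=0\) and the differential is \(-\eta_i\,d\ell_i\). The latter differentials are independent because \(\cD\) has relative normal crossings. This proves smoothness.

Over \(T\setminus D\), the variety \(P^\circ\) is the product of \(T\setminus D\) with the complement in \(\PP^{hN-1}\) of linear subspaces of codimension \(N\geq2\). So this open part has fundamental group \(\pi_1(T\setminus D)\). The rest of \(P^\circ\) consists of the divisors \(v_i=0\), each dominating \(D_i\). Since \(\ell_i=v_i^q/\eta_i\), a meridian of such a divisor maps to a conjugate of \(\delta_i^q\), where \(\delta_i\) is a meridian of \(D_i\). Therefore
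\[
\pi_1(P^\circ)=\pi_1(V_{\mathrm{sm}})^m/\langle\!\langle\delta_i^q\rangle\!\rangle .
\]
Each \(\delta_i\) comes from a punctured neighbourhood of an \(A_{q-1}\)-point in one of the factors. Such a neighbourhood has fundamental group \(\ZZ/q\), so \(\delta_i^q=1\) already holds in \(\pi_1(V_{\mathrm{sm}})^m\).
\end{proof}

We now restore the superscript \(\eps\). There is an ample line bundle \(\cH_0\) on \(\cP_0\) which is a tensor product of powers of the following: a relatively ample invertible twist \(\cO_{\cP_0}(\nu)\) with \(\nu\) sufficiently divisible, the pullbacks of the divisors \((\cD_i)_0\), and the pullbacks of \(\cO_{\PP^2}(1)\) and \(\cL_0\) from the \(m\) factors. Each of these lifts to every \(\cP^\eps\). So \(\cH_0\) lifts to a line bundle \(\cH^\eps\) on \(\cP^\eps\), which is again ample. After passing to a power, we may assume that all the \(\cH^\eps\) are very ample, that \(H^1(\cP_0,\cH_0)=0\), and that \(\cH_0\) is the \(l\)-th power of a very ample bundle for some \(l\geq n\). In particular, every section of \(\cH_0\) lifts to \(\cH^\eps\).

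\begin{construction}\label{cut}
Let \(c=\dim\cP_0-n\). Choose successively general sections \(\sigma_1,\dots,\sigma_c\) of \(\cH_0\), and let \(\cX_0\) be their zero scheme. For each \(\eps\), lift them to sections of \(\cH^\eps\), and let \(\cX^\eps\subset\cP^\eps\) be the zero scheme of the lifts.
\end{construction}

\begin{proposition}\label{examples}
\leavevmode
\begin{enumerate}
\item \(\cX_0\) is a smooth connected projective \(n\)-fold, and each \(\cX^\eps\) is a lifting of it.
\item The inclusion \(X^\eps\subset(P^\eps)^\circ\) induces an isomorphism \(\pi_1(X^\eps)\cong(\Gamma_{g,j})^m\), where \(j\) is the number of zero entries of \(\eps\).
\item If \(m=n\), the projection \(\cX^\eps\to\cB^n\) is finite.
\end{enumerate}
\end{proposition}

\begin{proof}
The complement of \(\cP_0^\circ\) has dimension less than \(c\), since \(N>n\). So \(\cX_0\) lies in \(\cP_0^\circ\), and it is smooth of dimension \(n\) by Bertini's theorem. Every point of \(\cX^\eps\) specializes to a point of \(\cX_0\). Hence \(\cX^\eps\) lies in \((\cP^\eps)^\circ\), and it is smooth over \(R\) by the Jacobian criterion. This gives (1) apart from connectedness, which will follow from that of \(X^\eps\).

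For (2) we use the following Lefschetz theorem \cite[Part II, 1.2]{GM}. If \(M\) is a smooth connected locally closed subvariety of a complex projective space, then a general linear section of \(M\) of dimension at least \(2\) is connected, and its inclusion into \(M\) is an isomorphism on \(\pi_1\). Take \(M=(P^\eps)^\circ\), embedded by \(H^\eps\). Consider the set of \(c\)-tuples of sections of \(H^\eps\) whose zero scheme in \(P^\eps\) lies in \(M\) and is smooth of dimension \(n\). It is Zariski open, hence connected, and it contains the tuple defining \(X^\eps\). The universal zero scheme over it is smooth and proper, hence a topological fibre bundle, and it maps to \(M\). So the conclusion of the Lefschetz theorem holds for every tuple in this set. Now (2) follows from Propositions~\ref{ambient} and~\ref{regular locus}.

For (3), by properness it is enough to show that \(\cX_0\to\cB_0^n\) has finite fibres. The fibres of \(\cP_0\to\cB_0^n\) have dimension at most \(n+hN-1=c\). So it suffices to prove the following: if a closed subset \(W\subset\cP_0\) has all its fibres \(W_b\) of dimension at most \(d\), with \(d\geq1\), then for general \(\sigma\) all fibres of \(W\cap\{\sigma=0\}\) have dimension less than \(d\). The pairs \((\sigma,b)\) with \(\dim(W_b\cap\{\sigma=0\})\geq d\) form a closed subset of \(H^0(\cP_0,\cH_0)\times\cB_0^n\). For fixed \(b\), such a \(\sigma\) vanishes on one of the finitely many \(d\)-dimensional components of \(W_b\). A projective variety of positive dimension imposes at least \(l+1>n\) conditions on forms of degree \(l\). Hence this closed subset does not dominate \(H^0(\cP_0,\cH_0)\).
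\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Part (1) is Proposition~\ref{examples} with \(m=1\).

For part (2), take \(g=0\), \(r=4\) and \(m=n\). Let \(\cX\) and \(\cY\) be the liftings given by \(\eps=(\varpi,\varpi,\varpi,\varpi)\) and \(\eps=(0,0,0,0)\) respectively. Then \(\pi_1(X)=1\) and \(\pi_1(Y)=(\Gamma_{0,4})^n\).

Map \(\Gamma_{0,4}\) onto \(\ZZ/q\) by \(\gamma_i\mapsto(-1)^i\). The kernel is \(\pi_1(C)\), where \(C\to B=\PP^1\) is a cyclic cover of degree \(q\), totally ramified over four points. The genus of \(C\) is \(q-1\geq2\). Let \(Y'\to Y\) be the \'etale cover corresponding to \(\pi_1(C)^n\). By the descriptions of the isomorphisms in Propositions~\ref{regular locus} and~\ref{ambient}, it agrees over \(U^n\) with the pullback of \(C^n\to B^n\). Since \(Y'\) is normal and \(C^n\) is finite over \(B^n\), the resulting rational map extends to a morphism \(Y'\to C^n\). This morphism is finite by Proposition~\ref{examples}~(3), and it is an isomorphism on \(\pi_1\) by construction. So the universal cover of \(Y\) is finite over that of \(C^n\), which is the polydisc.
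\end{proof}

\section{Complements and Remarks}

\subsection{Finite quotients}\label{finite}

\begin{proof}[Proof of Corollary~\ref{quotients}]
Assume (1). Then \(G/p(G)\) is a quotient of \(\pi_1(Y)\) of order prime to \(p\). By Riemann existence and the specialization theorem, the maximal pro-prime-to-\(p\) quotients of the profinite completions of \(\pi_1(X)\) and \(\pi_1(Y)\) are both isomorphic to that of the \'etale fundamental group of the special fibre. This gives (2).

Assume (2), and lift the images of the generators \(\alpha_i,\beta_i\) to \(G\). The product of the commutators of the lifts lies in \(p(G)\), so its inverse is a product \(\gamma_1\cdots\gamma_r\) of elements of \(p\)-power order. By appending pairs \(\gamma,\gamma^{-1}\), we arrange that the \(\gamma_i\) generate \(p(G)\). If \(q\geq3\) is a power of \(p\) killing all of them, we obtain a surjection \(\Gamma_{g,r}\to G\). Now apply Theorem~\ref{main}~(1) with \(n=2\).
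\end{proof}

\subsection{Final Remarks}

\begin{remark}
Replacing \(\cH_0\) by a further power, we can make \(\omega_{\cP_0^\circ}\otimes\cH_0\) globally generated. Since \(c\geq2\), adjunction then shows that \(\cX_0\), and hence each \(\cX^\eps\), has ample canonical bundle. So a single point in characteristic \(p\) of the moduli stack of canonically polarized surfaces is a specialization both of a simply connected surface and of a surface with Stein universal cover. Hodge numbers do not distinguish the two, as they agree for any two liftings of a surface \cite[Proposition 3.8]{Li}.
\end{remark}

\begin{remark}
The Shafarevich variety of Koll\'ar has dimension \(0\) for the \(X\) of Theorem~\ref{main}~(2), and dimension \(n\) for \(Y\). Thus the conjectured deformation invariance of this dimension \cite[Chapter 18]{Kollar} has no analogue for families passing through characteristic \(p\). Our examples say nothing about the conjecture over \(\CC\).
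\end{remark}

\begin{remark}\label{ramification}
For odd \(p\) and \(q=p\), our base has absolute ramification index \(p-1\). For \(g=0\) and \(r\geq2\) this cannot be lowered. Indeed, when the index is less than \(p-1\), the \(\mathrm{Pic}^\tau\) of a smooth projective scheme is flat \cite[\S4.1]{Raynaud}. A simply connected lifting over such a base forces the special fibre to have trivial \(\mathrm{Pic}^\tau\). Every other lifting \(\cY\) then has trivial \(\mathrm{Pic}^\tau\) too, so \(H_1(Y,\ZZ)=0\). But the abelianization of \(\Gamma_{0,r}\) is \((\ZZ/q)^{r-1}\).
\end{remark}

Remark~\ref{ramification} does not exclude perfect groups, and Corollary~\ref{quotients} realizes \(G\) only as a quotient. This leaves two problems that we have not solved.

\begin{question}
Let \(\cX\) and \(\cY\) be smooth projective schemes over a finite extension of \(W(k)\), with isomorphic special fibres and with \(X\) simply connected.
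\begin{enumerate}
\item Can \(\pi_1(Y)\) be infinite and residually finite when the base is \(W(k)\) and \(p\) is odd?
\item Can every finite group \(G\) with \(G=p(G)\) occur as \(\pi_1(Y)\) itself?
\end{enumerate}
\end{question}

\begin{thebibliography}{99}

\bibitem{Artal}
E.~Artal Bartolo, \emph{Sur les couples de Zariski}, J. Algebraic Geom. \textbf{3} (1994), 223--247.

\bibitem{ABST}
E.~Artal Bartolo, S.~Bannai, T.~Shirane and H.~Tokunaga, \emph{Torsion divisors of plane curves and Zariski pairs}, arXiv:1910.06490.

\bibitem{BMS}
B.~Bhatt, M.~Morrow and P.~Scholze, \emph{Integral \(p\)-adic Hodge theory}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{128} (2018), 219--397.

\bibitem{GM}
M.~Goresky and R.~MacPherson, \emph{Stratified Morse theory}, Ergeb. Math. Grenzgeb. (3), vol.~14, Springer, 1988.

\bibitem{SGA1}
A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math., vol.~224, Springer, 1971.

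\bibitem{Kollar}
J.~Koll\'ar, \emph{Shafarevich maps and automorphic forms}, Princeton University Press, 1995.

\bibitem{KV}
A.~Kresch and A.~Vistoli, \emph{On coverings of Deligne--Mumford stacks and surjectivity of the Brauer map}, Bull. London Math. Soc. \textbf{36} (2004), 188--192.

\bibitem{Li}
S.~Li, \emph{An example of liftings with different Hodge numbers}, arXiv:1805.11697.

\bibitem{Nori}
M.~V.~Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{16} (1983), 305--344.

\bibitem{Raynaud}
M.~Raynaud, \emph{``\(p\)-torsion'' du sch\'ema de Picard}, Ast\'erisque \textbf{64} (1979), 87--148.

\bibitem{SOS}
T.~Sekiguchi, F.~Oort and N.~Suwa, \emph{On the deformation of Artin--Schreier to Kummer}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{22} (1989), 345--375.

\bibitem{Serre}
J.-P.~Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique \(p\)}, Symposium internacional de topolog\'ia algebraica, Mexico, 1958, 24--53.

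\end{thebibliography}

\end{document}
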